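\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\Res}{Res}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Odd cohomology of $M_g$ below the genus via Witten's 4-spin class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show that $H^9(M_{10}; \QQ) \neq 0$, so that the moduli space of
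  smooth curves can have rational cohomology in an odd degree smaller
  than the genus.
  For every even genus $g \ge 4$ we prove an alternative.
  Either $H^{g - 1}(M_g; \QQ)$ is nonzero, or the integral Chow ring of
  $M_g$ has $p$-torsion for every prime $p > 2g + 1$ dividing
  $2^g - (-1)^{g/2}$.
  The main tool is a relation coming from Witten's 4-spin class.
  Its interior term vanishes modulo such a prime, while a Hodge
  integral shows that its boundary term does not.
\end{abstract}

\section{Introduction}

Let $M_g$ be the moduli space of smooth complex curves of genus $g$.
By Harer's stability theorem \cite{Ha85, Bo12} and the theorem of
Madsen and Weiss \cite{MW07}, its rational cohomology is a polynomial
ring in the $\kappa$-classes in degrees up to about $2g/3$.
In particular, there is no odd cohomology in this range.

The Euler characteristic computation of Harer and Zagier \cite{HZ86}
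shows that odd cohomology exists in abundance, and it is an open
problem to determine the degree in which it begins.
The first explicit example is Tommasi's class in $H^5(M_4; \QQ)$
\cite{To05}.
Many further classes have been found with graph complexes
\cite{CGP21, PW21}.
These examples all have degree larger than the genus, and we are not
aware of an example in the literature whose degree is smaller than the
genus.
Our first result provides one.

\begin{thm}
  \label{thm:ten}
  The group $H^9(M_{10}; \QQ)$ is nonzero.
\end{thm}

The proof uses the prime $41$, which divides $2^{10} + 1$.
Most of it works in any even genus $g = 2m$.
Set
\begin{equation*}
  N_g = 2^g - (-1)^m,
\end{equation*}
and let $N'_g$ be the largest divisor of $N_g$ whose prime factors are
all greater than $2g + 1$.
No such prime is the order of an automorphism of a curve of genus $g$.
We write $A^*(M_g)$ for the integral Chow ring of the moduli stack, in
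the sense of \cite{EG98}.

\begin{thm}
  \label{thm:alt}
  Let $g = 2m \ge 4$.
  Then $H^{g - 1}(M_g; \QQ) \neq 0$, or $A^m(M_g)$ contains an element
  of order $N'_g$.
\end{thm}

The theorem has content whenever $N'_g > 1$.
For instance,
\begin{equation*}
  N'_{10} = 41, \quad N'_{14} = 113, \quad N'_{16} = 257, \quad
  N'_{18} = 109, \quad N'_{22} = 397 \cdot 2113.
\end{equation*}
Since $N_g$ is divisible by one of the cyclotomic values $\Phi_g(2)$
and $\Phi_{2g}(2)$, Stewart's superlinear lower bound for their
largest prime factors \cite{St13} gives $N'_g > 1$ for all large even
$g$.

We do not decide which alternative holds when $g > 10$.
Thus the general problem of the lowest odd degree is not solved here,
and Theorem~\ref{thm:ten} is the only case in which we obtain an odd
class unconditionally.

We now describe the argument.
Classes in $H^{2m - 1}(M_g; \QQ)$ arise from cycles on the boundary of
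$\Mbar_g$ which are nonzero in the homology of the boundary but become
zero in $H^{2m}(\Mbar_g; \QQ)$.
This is the usual mechanism of the weight spectral sequence; see
\cite{BW26} for recent computations with tautological classes.
To find such a cycle, we write one $\kappa$-polynomial as a boundary
class in two different ways.

The polynomial is built from the first of the series
\begin{equation}
  \label{eq:AB}
  \begin{aligned}
    A(z) &= \sum_{i = 0}^\infty \frac{(1/4)_i (3/4)_i}{i!} z^i
    = 1 + \frac 3{16} z + \dotsb, \\
    B(z) &= \sum_{i = 0}^\infty \frac{(-1/4)_i (5/4)_i}{i!} z^i
    = 1 - \frac 5{16} z - \dotsb,
  \end{aligned}
\end{equation}
where $(x)_i = x(x + 1) \dotsm (x + i - 1)$.
Let $K_m$ be the degree $m$ part of $\exp(-\sum_i l_i \kappa_i)$,
where $\log A = \sum_i l_i z^i$.
One of the 4-spin relations of Pandharipande, Pixton and Zvonkine
\cite{PPZ19} takes the form
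\begin{equation*}
  N_g K_m = \text{boundary terms},
\end{equation*}
and only small primes occur in its denominators.
We show that the boundary term along the divisor of elliptic tails is
not divisible by any prime factor $p$ of $N'_g$.
For this we integrate against Faber's class
$\lambda_{g - 1}\lambda_{g - 2}$ \cite{Fa99}.
Hence any $p$-integral expression for $K_m$ as a boundary class must
be essentially different from the 4-spin expression.
In genus 10, Pixton's 3-spin relations \cite{PPZ15} provide such an
expression.

Theorem~\ref{thm:ten} uses the relations of \cite{PPZ15, PPZ19} only
in cohomology.
For Theorem~\ref{thm:alt} we also need that $K_m$ vanishes in the
rational Chow ring of $M_g$, which follows from work of Janda
\cite{Ja17, Ja18}.

\subsection*{Plan of the paper}

Section~\ref{sec:taut} fixes notation and constructs a $p$-integral
linear form on boundary cycles.
In Section~\ref{sec:four} we write out the two terms of the 4-spin
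relation that we need, and we evaluate the linear form on its boundary
part.
Section~\ref{sec:odd:crit} turns this into a criterion for odd
cohomology.
Theorems~\ref{thm:alt} and~\ref{thm:ten} are deduced in
Sections~\ref{sec:odd:tors} and~\ref{sec:odd:ten}.

\section{Tautological classes}
\label{sec:taut}

\subsection{Definitions}
\label{sec:taut:def}

All moduli spaces are regarded as stacks over $\CC$.
We use the $\kappa$-classes of Arbarello and Cornalba \cite{AC96}, so
that $\kappa_0 = 2g - 2 + n$ on $\Mbar_{g, n}$.
Maps forgetting markings are denoted by $\pi$, and $[x]_d$ is the part
of a class $x$ of complex degree $d$.

For a power series $f = \sum_i f_i z^i$ put
$\{f\} = \sum_i f_i \kappa_i$.
If $f_0 = 1$, put
\begin{equation*}
  K(f) = \exp(-\{\log f\}).
\end{equation*}
Thus $K_m = [K(A)]_m$.
The push-forward and pull-back formulas of \cite{AC96} give the
standard identities
\begin{equation}
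  \label{eq:Kpush}
  K(f) = \sum_{k = 0}^\infty \frac 1{k!}
  \pi_* \prod_{i = n + 1}^{n + k} \psi_i (1 - f(\psi_i))
  \qquad \text{on } \Mbar_{g, n}
\end{equation}
and
\begin{equation}
  \label{eq:Kpull}
  \pi^* K(f) = K(f) f(\psi_{n + 1})
  \qquad \text{on } \Mbar_{g, n + 1}.
\end{equation}
We will also use that $\psi_i$ and $\pi^*\psi_i$ agree after
multiplication by the cotangent line classes of all forgotten markings.

\subsection{Hodge integrals}
\label{sec:taut:hodge}

Let $h \ge 2$, and let $\beta_{2h}$ be the $2h$-th Bernoulli number.
For a class $x \in H^*(\Mbar_{h, n}; \QQ)$ define
\begin{equation*}
  \langle x \rangle
  = \frac{2^{2h - 1} (2h)!}{|\beta_{2h}|}
  \int\limits_{\Mbar_{h, n}} x\, \lambda_h \lambda_{h - 1}.
\end{equation*}
Faber's intersection number formula, conjectured in \cite{Fa99} and
proved in \cite{GP98, Gi01} and in \cite{LX09}, states that
\begin{equation}
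  \label{eq:faber}
  \langle \psi_1^{k_1} \dotsm \psi_n^{k_n} \rangle
  = \frac{(2h - 3 + n)!}{\prod_i (2k_i - 1)!!}
\end{equation}
when all $k_i \ge 1$ and $\sum_i (k_i - 1) = h - 2$.
With the convention $(-1)!! = 1$, it remains true when $k_1 = 0$ and
all other $k_i$ are at least $2$.
This follows from the string equation, because in that case
$\sum_{i \ge 2} (2k_i - 1) = 2h - 3 + n$.

\begin{lemma}
  \label{lem:hodge}
  Let $x \in H^*(\Mbar_{h, 1}; \QQ)$.
  \begin{enumerate}
  \item If $x$ restricts to zero on $M_{h, 1}$, then
    $\langle x \rangle = 0$.
    The same holds for $\Mbar_h$ and $M_h$.
  \item If $p > 2h + 1$ is prime and $x$ comes from
    $H^*(\Mbar_{h, 1}; \Zp)$, then $\langle x \rangle \in \Zp$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  A class vanishing on the interior is a sum of push-forwards from the
  normalizations of the boundary divisors
  \cite[Corollaire~8.2.8]{De74}.
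  With at most one marking there are no rational tails, so
  $\lambda_h \lambda_{h - 1}$ vanishes on each of these divisors
  \cite{Fa99}.
  This proves the first part.

  For the second part, recall from \cite{Fa99} and \cite{Mu83} that
  \begin{equation*}
    \lambda_h \lambda_{h - 1} = (-1)^{h - 1} (2h - 1)!\, \ch_{2h - 1}(\mathbb E),
    \qquad
    \ch_{2h - 1}(\mathbb E) = \frac{\beta_{2h}}{(2h)!}\, \mu,
  \end{equation*}
  where $\mu$ is the sum of $\kappa_{2h - 1} - \psi_1^{2h - 1}$ and of
  boundary push-forwards of $\psi$-monomials with coefficients in
  $\ZZ[1/2]$.
  The Bernoulli number therefore cancels, and
  \begin{equation*}
    \langle x \rangle = \pm 2^{2h - 1} (2h - 1)! \int x \mu.
  \end{equation*}
  The automorphism groups of the points of $\Mbar_{h, 1}$ have order
  prime to $p$.
  Hence the integral of a class with $\Zp$-coefficients lies in $\Zp$.
\end{proof}

\subsection{A linear form on boundary cycles}
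\label{sec:taut:form}

From now on, let
\begin{equation*}
  g = 2m \ge 4, \qquad h = g - 1,
\end{equation*}
and let $p > 2g + 1$ be prime.
Let $\iota\colon \partial \to \Mbar_g$ be the inclusion of the
boundary, and set
\begin{equation*}
  Z = A_{3g - 3 - m}(\partial) \otimes \Zp.
\end{equation*}
Elements of $Z$ will be called \emph{boundary cycles}.
For $c \in Z$, we write $\iota_* c$ for its image in
$H^{2m}(\Mbar_g; \QQ)$.

The curves with exactly one node, at which an elliptic tail is
attached, form an open substack
\begin{equation*}
  U \cong M_{h, 1} \times M_{1, 1}
\end{equation*}
of $\partial$.
Given $c \in Z$, restrict it to $U$ and extend the result to a Chow
class with $\Zp$-coefficients on $\Mbar_{h, 1} \times \Mbar_{1, 1}$.
Fixing a point of $M_{1, 1}$, we obtain a cohomology class $w(c)$ of
complex degree $m - 1$ on $\Mbar_{h, 1}$.

\begin{defi}
  We set $\rho(c) = \langle w(c)\, \kappa_{m - 1} \rangle$.
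\end{defi}

By Lemma~\ref{lem:hodge}, this number does not depend on the choice of
extension, and
\begin{equation*}
  \rho\colon Z \to \Zp
\end{equation*}
is a $\Zp$-linear map.

\begin{lemma}
  \label{lem:odd}
  If there is a boundary cycle $c$ with $\iota_* c = 0$ and
  $\rho(c) \neq 0$, then $H^{g - 1}(M_g; \QQ) \neq 0$.
\end{lemma}
\begin{proof}
  Put $k = 2(3g - 3 - m)$.
  The long exact sequence of Borel--Moore homology, combined with
  Poincar\'e duality, gives an exact sequence
  \begin{equation*}
    H^{2m - 1}(M_g; \QQ) \to H_k(\partial; \QQ) \to H^{2m}(\Mbar_g; \QQ).
  \end{equation*}
  If the first group vanishes, then $c$ is zero in
  $H_k(\partial; \QQ)$.
  Its restriction to the smooth open substack $U$ is then zero in
  $H^{2m - 2}(U; \QQ)$.
  So $w(c)$ vanishes on $M_{h, 1}$, and $\rho(c) = 0$ by
  Lemma~\ref{lem:hodge}.
\end{proof}

\section{Witten's 4-spin class}
\label{sec:four}

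\subsection{The shifted theory}
\label{sec:four:cohft}

We recall the case $r = 4$ of the first family of relations in
\cite{PPZ19}.
It comes from shifting Witten's class in the direction of the last
basis vector.

The state space has a basis $e_0, e_1, e_2$, with unit $e_0$ and
metric $\eta(e_i, e_j) = \delta_{i + j, 2}$.
The product at the shifted point is
\begin{equation*}
  e_1^2 = e_0 + e_2, \qquad e_1 e_2 = e_1, \qquad e_2^2 = e_0.
\end{equation*}
This algebra has three characters $\chi$.
We list them together with the numbers $\Delta_\chi$ determined by
$\eta(v, e_0) = \sum_\chi \Delta_\chi^{-1} \chi(v)$:
\begin{equation*}
  \begin{array}{c|ccc}
    \chi(e_1) & \sqrt 2 & -\sqrt 2 & 0 \\
    \zeta_\chi := \chi(e_2) & 1 & 1 & -1 \\
    \Delta_\chi & 4 & 4 & -2
  \end{array}
\end{equation*}
The associated topological field theory is
\begin{equation*}
  \omega_{g, n}(v_1, \dotsc, v_n)
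  = \sum_\chi \Delta_\chi^{g - 1} \prod_{i = 1}^n \chi(v_i).
\end{equation*}
The inverse $R$-matrix is determined by
\begin{equation}
  \label{eq:R}
  \chi(R^{-1}(z) e_0) = A(\zeta_\chi z), \quad
  R^{-1}(z) e_1 = e_1, \quad
  \chi(R^{-1}(z) e_2) = \zeta_\chi B(\zeta_\chi z),
\end{equation}
with $A$ and $B$ as in \eqref{eq:AB}.
Our variable $z$ differs from that of \cite{PPZ19} by a nonzero
constant factor, which only rescales each homogeneous relation.

The class $R\omega_{g, 0}$ is a sum over stable graphs $\Gamma$,
weighted by $1/|\Aut \Gamma|$, of push-forwards under gluing maps.
Each vertex carries $\omega$, with any number $k$ of extra insertions
\begin{equation*}
  \psi\, (e_0 - R^{-1}(\psi) e_0).
\end{equation*}
These are weighted by $1/k!$, and their markings are forgotten.
Each edge carries the bivector
\begin{equation}
  \label{eq:edge}
  \frac{\eta^{-1} - (R^{-1}(\psi') \otimes R^{-1}(\psi''))\, \eta^{-1}}{\psi' + \psi''}.
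\end{equation}
Teleman's classification \cite{Te12} identifies this sum with the
shifted Witten class, up to a rescaling in each degree.
The known degree of Witten's class then gives the following result.

\begin{thm}[\cite{PPZ19}]
  \label{thm:ppz}
  We have $[R\omega_{g, 0}]_d = 0$ in $H^{2d}(\Mbar_g; \QQ)$ for all
  $d > (g - 1)/2$.
\end{thm}

\subsection{The relation in degree $g/2$}
\label{sec:four:rel}

We apply Theorem~\ref{thm:ppz} with $d = m$.
To describe the outcome, define classes on $\Mbar_{h, 1}$ by
\begin{equation*}
  a = \left[K(A) \frac{1 - A(\psi_1)}{\psi_1}\right]_{m - 1}, \qquad
  b = \left[K(A) \frac{1 - B(\psi_1)}{\psi_1}\right]_{m - 1}, \qquad
  u = a - b.
\end{equation*}
They are polynomials in the $\kappa$-classes and $\psi_1$ with
coefficients in $\Zp$.

\begin{proposition}
  \label{prop:rel}
  There is a boundary cycle $c_{\mathrm W} \in Z$ such that
  \begin{equation*}
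    \iota_* c_{\mathrm W} = N_g K_m
    \qquad \text{and} \qquad
    \rho(c_{\mathrm W}) \equiv -3 \cdot 2^{g - 2} \langle u\, \kappa_{m - 1} \rangle
    \pmod{N_g \Zp}.
  \end{equation*}
\end{proposition}
\begin{proof}
  We first check integrality.
  A term of degree $m$ has at most $m$ edges and at most $m$ extra
  insertions.
  It involves only the coefficients of $A$ and $B$ up to $z^m$.
  Moreover $|\Aut \Gamma|$ divides $2^m m!$, and the division in
  \eqref{eq:edge} introduces no denominators.
  So all coefficients of $[R\omega_{g, 0}]_m$ lie in $\Zp$, and the
  graphs with at least one edge define a boundary cycle $c$.

  By \eqref{eq:Kpush} and \eqref{eq:R}, the graph without edges
  contributes
  \begin{equation*}
    \sum_\chi \Delta_\chi^{g - 1} \zeta_\chi^m K_m
    = \left(2 \cdot 4^{g - 1} + (-2)^{g - 1} (-1)^m\right) K_m
    = 2^{g - 1} N_g K_m.
  \end{equation*}
  Therefore $c_{\mathrm W} = -2^{1 - g} c$ satisfies
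  $\iota_* c_{\mathrm W} = N_g K_m$.

  Only the graph with one edge and vertices of genera $h$ and $1$
  contributes to the restriction of $c$ to $U$.
  Once a point of $M_{1, 1}$ is fixed, all classes of positive degree
  on the elliptic vertex vanish.
  That vertex then contributes the linear form $\omega_{1, 1}$, which
  takes the values $3, 0, 1$ on $e_0, e_1, e_2$.
  The vector dual to it under $\eta$ is $e_0 + 3e_2$.
  So the edge inserts
  \begin{equation*}
    \frac{1 - R^{-1}(\psi_1)}{\psi_1}\, (e_0 + 3e_2)
  \end{equation*}
  at the vertex of genus $h$.

  Each of the two characters with $\zeta_\chi = 1$ now gives
  $4^{h - 1}(a + 3b)$.
  The third character gives $(-2)^{h - 1} (-1)^m (a - 3b)$.
  Since $h$ is odd and $(-1)^m = 2^{h + 1} - N_g$, we may take
  \begin{align*}
    w(c) &= 2^{h - 1} \left(2^h (a + 3b) + (-1)^m (a - 3b)\right) \\
    &= 2^{h - 1} \left(3 \cdot 2^h u - N_g (a - 3b)\right).
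  \end{align*}
  Multiplying by $-2^{-h} \kappa_{m - 1}$ and applying the second part
  of Lemma~\ref{lem:hodge} gives the congruence.
\end{proof}

\begin{ex}
  As a check on the normalizations, the same graph sum in genus $2$
  reads
  \begin{equation*}
    \frac 1{16} \left(-30 \kappa_1 + 6 \delta_0 + 42 \delta_1\right) = 0.
  \end{equation*}
  This is Mumford's relation $5\kappa_1 = \delta_0 + 7\delta_1$
  \cite{Mu83}, and indeed $N_2 = 5$.
\end{ex}

\subsection{Computing the integral}
\label{sec:four:int}

It remains to see that the integral in Proposition~\ref{prop:rel} is
not divisible by $p$.

\begin{proposition}
  \label{prop:int}
  With $j = m - 1$, we have
  \begin{equation*}
    \langle u\, \kappa_j \rangle
    = -\frac{(2h)!}{2^{2h - 1}} \cdot \frac{(4j)!!}{j!\, (4j + 1)!!}.
  \end{equation*}
  In particular, this number is a unit in $\Zp$.
\end{proposition}
\begin{proof}
  We convert the integral into a residue on a rational curve.
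  Put $\varphi = (B - A)/z$, so that
  $u = [K(A) \varphi(\psi_1)]_j$.
  Since $h - 1 = 2j$, the other homogeneous parts of
  $K(A) \varphi(\psi_1)$ do not contribute.
  By \eqref{eq:Kpull} and \eqref{eq:Kpush},
  \begin{equation}
    \label{eq:expand}
    \langle u\, \kappa_j \rangle
    = \sum_{k = 0}^\infty \frac 1{k!}
    \left\langle \varphi(\psi_1)\, \psi_2^{j + 1} A(\psi_2)
      \prod_{i = 3}^{k + 2} \psi_i (1 - A(\psi_i)) \right\rangle.
  \end{equation}
  Every marking other than the first carries at least $\psi^2$, so
  \eqref{eq:faber} applies to all terms.

  Define a linear transform $T$ by
  \begin{equation*}
    T(z^k) = \frac{2^{k - 1}}{(2k - 1)!!}\, x^{2k - 1}.
  \end{equation*}
  Writing $E = x^2$, we have $\frac{d}{dE} T(zf) = T(f)$.
  Formula \eqref{eq:faber} becomes
  \begin{equation*}
    \left\langle \prod_{i = 1}^n f_i(\psi_i) \right\rangle
    = 2^{2 - h} (2h - 3 + n)!\; [x^{2h - 4 + n}] \prod_{i = 1}^n T(f_i),
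  \end{equation*}
  where the bracket extracts a coefficient.
  Set $\ell_i = T(z^{i + 1} A)$ and $y = \ell_0$, so that
  $T(z(1 - A)) = x - y$.
  The sum over $k$ in \eqref{eq:expand} is then a binomial series, and
  we find
  \begin{align}
    \langle u\, \kappa_j \rangle
    &= 2^{2 - h} (2h - 1)!\; [x^{2h - 2}]\, T(\varphi)\, \ell_j\, (y/x)^{-2h}
      \notag \\
    &= 2^{1 - h} (2h - 1)! \Res_{x = 0} \frac{\ell_j}{y^{2h}}\, dT(z\varphi).
      \label{eq:res}
  \end{align}

  We now use $y$ as the local coordinate.
  Let $A_i$ be the coefficients of $A$.
  Then
  \begin{equation*}
    y = \sum_{i = 0}^\infty A_i \frac{x^{2i + 1}}{(3/2)_i}
    = \sqrt{1 + x} - \sqrt{1 - x},
    \qquad \text{so} \qquad
    E = y^2 - \frac{y^4}4.
  \end{equation*}
  From \eqref{eq:AB}, the coefficients of $\varphi$ are
  $\varphi_i = -\frac 12 (4i + 1) A_i$.
  Hence
  \begin{equation*}
    T(z\varphi) = -\frac 12 \left(2x \frac{dy}{dx} - y\right)
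    = -\frac y{2 - y^2}.
  \end{equation*}
  Finally, $\ell_j$ is the $j$-fold primitive of $y$ with respect to
  $E$, that is,
  \begin{equation}
    \label{eq:ell}
    \ell_j = \frac 1{j!} \int\limits_0^y (E(y) - E(s))^j \, ds.
  \end{equation}
  This is an odd polynomial in $y$ of degree $4j + 1 = 2h - 1$.

  Let $G = \ell_j / y^{2h}$, and consider the rational differential
  \begin{equation*}
    \theta = G \; d\!\left(\frac y{2 - y^2}\right).
  \end{equation*}
  It is invariant under $y \mapsto -y$.
  It is regular at infinity, so its poles lie at $0$ and
  $\pm\sqrt 2$.
  The function $y/(2 - y^2)$ has a simple pole with residue $-1/2$ at
  $\sqrt 2$.
  Integration by parts therefore gives
  \begin{equation*}
    \Res_{y = 0} \theta = -2 \Res_{y = \sqrt 2} \theta = -G'(\sqrt 2).
  \end{equation*}
  The derivative $d\ell_j/dy = \ell_{j - 1}\, dE/dy$ vanishes at
  $\sqrt 2$, so
  \begin{equation*}
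    -G'(\sqrt 2) = \frac{2h}{2^h} \cdot \frac{\ell_j(\sqrt 2)}{\sqrt 2}.
  \end{equation*}
  Since $E(\sqrt 2) - E(s) = (1 - s^2/2)^2$, equation \eqref{eq:ell}
  yields
  \begin{equation*}
    \frac{\ell_j(\sqrt 2)}{\sqrt 2}
    = \frac 1{j!} \int\limits_0^1 (1 - t^2)^{2j} \, dt
    = \frac{(4j)!!}{j!\, (4j + 1)!!}.
  \end{equation*}
  Substituting into \eqref{eq:res} proves the formula.
  All primes occurring in it are at most $2h$, and $2h < p$.
\end{proof}

\begin{ex}
  For $h = 3$ we have $u = \frac 3{32} (\kappa_1 - 5\psi_1)$.
  Formula \eqref{eq:faber} gives $\langle \kappa_1^2 \rangle = 72$ and
  $\langle \psi_1 \kappa_1 \rangle = 40$.
  So $\langle u\, \kappa_1 \rangle = -12$, in agreement with
  Proposition~\ref{prop:int}.
\end{ex}

\section{Odd cohomology}
\label{sec:odd}

\subsection{A criterion}
\label{sec:odd:crit}

Let $v_p$ be the $p$-adic valuation.

\begin{proposition}
  \label{prop:crit}
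  Let $g = 2m \ge 4$, and let $p > 2g + 1$ be prime.
  Suppose that there are $c \in Z$ and $t \in \Zp$ with
  \begin{equation*}
    \iota_* c = t K_m \qquad \text{and} \qquad v_p(t) < v_p(N_g).
  \end{equation*}
  Then $H^{g - 1}(M_g; \QQ) \neq 0$.
\end{proposition}
\begin{proof}
  The hypothesis implies that $p$ divides $N_g$.
  By Propositions~\ref{prop:rel} and~\ref{prop:int}, the number
  $\rho(c_{\mathrm W})$ is then a unit in $\Zp$.
  Consider
  \begin{equation*}
    c' = c_{\mathrm W} - \frac{N_g}t\, c.
  \end{equation*}
  We have $\iota_* c' = 0$.
  Since $N_g/t \in p\Zp$ and $\rho(c) \in \Zp$, the number $\rho(c')$
  is also a unit.
  Now apply Lemma~\ref{lem:odd}.
\end{proof}

\subsection{Torsion in the Chow ring}
\label{sec:odd:tors}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
  By \cite{Ja18}, the relations of Theorem~\ref{thm:ppz} are
  consequences of Pixton's relations.
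  By \cite{Ja17}, Pixton's relations hold in the rational Chow ring.
  Restricting the 4-spin relation to $M_g$ shows that $K_m$ is zero in
  $A^m(M_g) \otimes \QQ$.

  Assume that $H^{g - 1}(M_g; \QQ) = 0$, and let $p$ be a prime factor
  of $N'_g$.
  The polynomial $K_m$ has coefficients in $\Zp$, so it defines a
  torsion element of $A^m(M_g) \otimes \Zp$.
  Let $t$ be its order.
  By the excision sequence for Chow groups, $tK_m$ is the image of a
  boundary cycle.
  Proposition~\ref{prop:crit} forces $v_p(t) \ge v_p(N_g)$.

  Thus $A^m(M_g)$ has an element of order $p^{v_p(N_g)}$ for every
  prime factor $p$ of $N'_g$.
  The sum of these elements has order $N'_g$.
\end{proof}

\subsection{Genus ten}
\label{sec:odd:ten}

Let $g = 10$, $m = 5$ and $p = 41$, so that $N_g = 25 \cdot 41$.
We will verify the hypothesis of Proposition~\ref{prop:crit} with
$t = 1$.

We normalize the Faber--Zagier series as
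\begin{equation*}
  \sA = \sum_{i = 0}^\infty \frac{(6i)!}{(3i)! (2i)!} \left(\frac z{72}\right)^i,
  \qquad
  \sB = \sum_{i = 0}^\infty \frac{(6i)!}{(3i)! (2i)!} \frac{1 + 6i}{1 - 6i} \left(\frac z{72}\right)^i,
\end{equation*}
and put $\sC = \sB/\sA$.
We need the following case of Pixton's relations \cite{PPZ15}.
If
\begin{equation*}
  3d > g - 1 + n \qquad \text{and} \qquad d \equiv g - 1 + n \pmod 2,
\end{equation*}
then in $H^{2d}(\Mbar_{g, n}; \QQ)$ the class
\begin{equation}
  \label{eq:pixton}
  \left[K(\sA) \prod_{i = 1}^n \sB(\psi_i)\right]_d
\end{equation}
equals an explicit sum over stable graphs with at least one edge.
This sum has the same shape as the one in
Section~\ref{sec:four:cohft}.
It is built from the coefficients of $\sA$ and $\sB$ up to $z^d$,
powers of $2$, and the factors $1/k!$ and $1/|\Aut \Gamma|$.
For $d \le 5$ it is therefore $41$-integral.

Multiply such a relation by $\prod_i \psi_i^{k_i}$ with all
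$k_i \ge 1$, and push it forward to $\Mbar_g$.
A graph with at least one edge and a vertex of genus $g$ has a
rational vertex with one node and $s$ markings, for some $s \ge 2$.
The moduli space at that vertex has dimension $s - 2$, so the
$\psi$-classes kill this term.
All remaining graphs with an edge map into $\partial$.
Hence the push-forward of the main term is the image of a
$41$-integral cycle on $\partial$.

We compute the main terms with \eqref{eq:Kpull} and
$\pi_*(\psi_1^{i + 1} \psi_2^{j + 1}) = \kappa_i \kappa_j + \kappa_{i + j}$.
Here $\kappa_0 = 18$.
This gives four polynomials of degree $5$ which lie in $\iota_* Z$:
\begin{align*}
  P_1 &= [K(\sA)]_5, \\
  P_2 &= [K(\sA) \{z\sC\}]_5, \\
  P_3 &= [K(\sA) (\{\sC\}^2 + \{\sC^2\})]_5 - 342 P_1, \\
  P_4 &= \kappa_1 [K(\sA) \{\sC\}]_4.
\end{align*}
The first is \eqref{eq:pixton} with $(n, d) = (0, 5)$.
The second comes from $(n, d) = (1, 4)$ with $k_1 = 2$.
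The third comes from $(n, d) = (2, 5)$ with $k_1 = k_2 = 1$.
The fourth comes from $(n, d) = (1, 4)$ with $k_1 = 1$.

\begin{lemma}
  \label{lem:rank}
  The polynomials $P_1, \dotsc, P_4$ are linearly independent modulo
  $41$.
\end{lemma}
\begin{proof}
  Up to order five,
  \begin{align*}
    \log \sA &= \frac 56 z + 5z^2 + \frac{1105}{18} z^3 + 1130 z^4 + \frac{82825}3 z^5, \\
    \sC &= 1 - 2z - 10z^2 - 120z^3 - 2210z^4 - 54240z^5.
  \end{align*}
  Modulo $41$ this gives
  \begin{align*}
    -\log \sA &\equiv 6z - 5z^2 - 9z^3 + 18z^4 + 12z^5, \\
    \sC &\equiv 1 - 2z - 10z^2 + 3z^3 + 4z^4 + 3z^5, \\
    \sC^2 &\equiv 1 - 4z - 16z^2 + 5z^3 + 14z^4 + 12z^5.
  \end{align*}
  We read off the following coefficients of the $P_i$ modulo $41$:
  \begin{equation*}
    \begin{array}{c|cccc}
      & \kappa_5 & \kappa_4 \kappa_1 & \kappa_3 \kappa_2 & \kappa_3 \kappa_1^2 \\ \hline
      P_1 & 12 & 26 & 4 & 2 \\
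      P_2 & 4 & 36 & 27 & 12 \\
      P_3 & 38 & 15 & 12 & 3 \\
      P_4 & 0 & 0 & 0 & 7
    \end{array}
  \end{equation*}
  The upper left $3 \times 3$ minor is congruent to $20$.
  So the determinant is congruent to $17$, which is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ten}]
  Faber \cite{Fa99} determined the tautological ring of $M_{10}$.
  In particular, he found that the pairing
  $(P, Q) \mapsto \langle PQ \rangle$ on $\Mbar_{10}$, between
  $\kappa$-polynomials of degrees $5$ and $3$, has rank $3$.
  There are seven $\kappa$-monomials of degree $5$.
  By Lemma~\ref{lem:hodge}, the polynomials of degree $5$ which vanish
  in $H^{10}(M_{10}; \QQ)$ therefore form a space of dimension at most
  $4$.
  By Lemma~\ref{lem:rank}, the $P_i$ are a basis of this space.

  Proposition~\ref{prop:rel} shows that $K_5$ lies in the same space.
  So there is an identity of polynomials
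  \begin{equation*}
    K_5 = t_1 P_1 + t_2 P_2 + t_3 P_3 + t_4 P_4, \qquad t_i \in \QQ.
  \end{equation*}
  The coefficients of $K_5$ are $41$-integral.
  By Lemma~\ref{lem:rank} and Cramer's rule, so are the $t_i$.
  Hence $K_5 \in \iota_* Z$.
  Proposition~\ref{prop:crit}, applied with $t = 1$, gives
  $H^9(M_{10}; \QQ) \neq 0$.
\end{proof}

\begin{remark}
  The four columns in Lemma~\ref{lem:rank} determine the $t_i$ modulo
  $41$:
  \begin{equation*}
    16^5 K_5 \equiv 10 P_1 + 27 P_2 + 16 P_3 + 21 P_4 \pmod{41}.
  \end{equation*}
  The coefficients of the three other monomials
  $\kappa_2^2 \kappa_1$, $\kappa_2 \kappa_1^3$ and $\kappa_1^5$ also
  agree on the two sides.
  This is an independent check of the computation.
\end{remark}

\begin{remark}
  The last proof applies in any even genus for which some prime factor
  $p$ of $N'_g$ has the following property.
  The Faber--Zagier relations of degree $g/2$ have rank modulo $p$
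  equal to the dimension of the space of all cohomological
  $\kappa$-relations in that degree.
  We have checked this only for $g = 10$.
\end{remark}

\end{document}
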